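\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[centering,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Pbb{\mathbb P}
\def\Ac{\mathcal A}
\def\Bc{\mathcal B}
\def\Dc{\mathcal D}
\def\Oc{\mathcal O}
\def\Pc{\mathcal P}
\def\Tc{\mathcal T}
\def\Wc{\mathcal W}
\def\e{\mathbf e}
\def\la{\lambda}
\def\ad{\operatorname{ad}}
\def\cl{\operatorname{cl}}
\def\Im{\operatorname{Im}}
\def\NS{\operatorname{NS}}

\begin{document}

\title{Double elliptic Ruijsenaars systems and the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

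\begin{abstract}
We prove that both proposed double elliptic versions of the $N$-particle Ruijsenaars system are integrable for every $N$: the theta-functional Hamiltonians of Braden, Marshakov, Mironov and Morozov Poisson commute and form a self-dual system, and the difference operators of Koroteev and Shakirov commute. For very general parameters we also quantize, to all orders in $\hbar$, the self-dual system, its duality, and an action of the modular group which appears when the two elliptic moduli are equal. The proofs rest on the Fourier--Mukai transform and on general results about Lagrangian fibrations. In particular, we show that a projective hyperk\"ahler manifold has a canonical deformation quantization in which all of its Lagrangian fibrations are quantum integrable.
\end{abstract}

\maketitle

\section{Introduction}

In this article we establish the classical and quantum integrability of the double elliptic Ruijsenaars system with any number of particles, and relate its self-duality to an action of the modular group.

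The problem arises as follows. The hyperbolic Ruijsenaars system~\cite{Rui87} is \emph{self-dual}: its action variables are the coordinates of a second copy of the same system~\cite{Rui88}. After quantization this becomes a symmetry of the wavefunctions of~\cite{HR14} between coordinate and spectral variables, see~\cite{BDKK24, BKh24}. For two particles, Di Francesco, Kedem, Khoroshkin, Schrader and Shapiro~\cite{DKKSS24} traced this symmetry to the modular group. The phase space carries an integrable system for each simple closed curve on a punctured torus, the group $SL(2,\Z)$ permutes these systems as in Cherednik's theory~\cite{Che05}, and the wavefunction is a matrix coefficient of the element $S$ which exchanges two of them.

The elliptic Ruijsenaars system has no such symmetry, being elliptic in the coordinates and exponential in the momenta. To restore it one needs a \emph{double elliptic} system, elliptic in both, which would stand at the top of the Calogero--Ruijsenaars hierarchy. The search for it began in~\cite{FGNR00, BMMM00}, and has produced two candidates.

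The first is a classical system proposed in~\cite{BMMM00, MM00}. One takes the period matrix $\Pi(a)$ of a family of spectral curves, later identified in~\cite{BH03} as curves in an abelian surface, and splits the Riemann theta function $\theta(p\,|\,\Pi(a))$ into $N$ components $\theta_r$. The \emph{involutivity conjecture} asserts that
\begin{equation}
\label{eq:conj1}
\left\{\theta_r/\theta_0,\ \theta_{r'}/\theta_0\right\}=0
\end{equation}
for the symplectic form $\sum_i da_i\wedge dp_i$. The theta-constant identities behind the three-particle case were found and proved in~\cite{AMMZ13, ABMMZ15}, and for more particles the conjecture was tested by series expansions. The construction of a quantum self-dual system is discussed as an open problem in the survey~\cite{MM24}.

The second candidate is quantum. Koroteev and Shakirov~\cite{KS20} wrote down explicit difference operators $O_r$ of infinite order, which deform the Macdonald operators by two elliptic parameters. On the strength of low order computations they conjectured that
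\begin{equation}
\label{eq:conj2}
\left[O_0^{-1}O_r,\ O_0^{-1}O_{r'}\right]=0.
\end{equation}
A determinant representation of these operators was given in~\cite{GZ21}; see also~\cite{Dia26} for recent work on the hierarchy. We know of no earlier proof of either conjecture for general $N$.

We prove~\eqref{eq:conj1} in Theorem~\ref{thm:selfdual} and~\eqref{eq:conj2} in Theorem~\ref{thm:KS}. In both cases the phase space, with the center of mass removed, is a compact hyperk\"ahler manifold. For the first system it carries two Lagrangian fibrations, which are exchanged by the Fourier--Mukai transform. When the two elliptic moduli coincide, this transform is the element $S$ in an action of $SL(2,\Z)$, see Theorem~\ref{thm:modular}.

The quantum statements come from two results valid for any projective hyperk\"ahler manifold $X$. Theorem~\ref{thm:automatic} says that commutativity is automatic: lifts of the Hamiltonians of a Lagrangian fibration to a deformation quantization commute as soon as they have no poles on the general fiber. Theorem~\ref{thm:canonical} says that $X$ has a canonical quantization in which such lifts exist for all Lagrangian fibrations at once. The first result gives~\eqref{eq:conj2}, as an identity exact in $q$. The second gives a quantum self-dual double elliptic system with its modular symmetry, see Corollary~\ref{cor:quantum}. This last system is formal in $\hbar$, and we do not construct a Hilbert space for it.

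Several ideas that we use are due to others. Integrable systems on Hilbert schemes of surfaces, and the role of Fourier--Mukai type dualities, were brought into this subject in~\cite{FGNR00, GNR01}. The Lagrangian fibration underlying the Koroteev--Shakirov operators is the one found by Gulbrandsen~\cite{Gul07}, following Yoshioka~\cite{Yos01}. Enriquez and Rubtsov~\cite{ER03} obtained commuting ratios of determinants from a fixed linear system on a surface, whereas in our case the line bundle moves. A cohomological obstruction theory for quantum integrability was developed by Garay and van Straten~\cite{GvS10}, and the restriction of the class of a quantization to a Lagrangian appears in~\cite{BGKP16}.

The paper ends with the construction of joint eigenfunctions of the Koroteev--Shakirov operators, which deform the Macdonald polynomials. The results from algebraic geometry that we quote are stated in the appendix, with labels (H1)--(H5) and (S1)--(S3).

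\section{Two double elliptic systems}

This section fixes the notation and defines the two systems. Both conjectures are empty for two particles, so we assume $N\ge3$. We write $\e(x)=e^{2\pi ix}$. For $n\in\C^N$ we put $|n|=\sum_in_i$ and $\bar n=n-\frac{|n|}{N}(1,\dots,1)$. The set
$$
P_r=\{\bar n\;|\;n\in\Z^N,\ |n|=r\}
$$
depends only on $r$ modulo $N$, and $Q=P_0$ is the root lattice.

\subsection{Spectral curves}
Let $\tau,\sigma,m\in\C$ satisfy $\Im\tau>0$ and $\Im\tau\cdot\Im\sigma>N(\Im m)^2$. Consider the abelian surface $A=A_{\tau,\sigma}=\C^2/\Lambda$, with coordinates $z=(\xi,\eta)$, where $\Lambda$ has the basis
$$
f_1=(1,0),\qquad f_2=(\tau,Nm),\qquad f_3=(0,1),\qquad f_4=(m,\sigma).
$$
The theta functions
\begin{equation}
\label{eq:vartheta}
\vartheta^{\tau,\sigma}_r(z)=\sum_{k\in r+N\Z}\ \sum_{n\in\Z}\e\Big(\frac{\tau k^2}{2N}+mkn+\frac{\sigma n^2}{2}+k\xi+n\eta\Big),\qquad r\in\Z/N,
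\end{equation}
form a basis of sections of an ample line bundle $L$ of type $(1,N)$, with $L^2=2N$. A \emph{spectral curve} is a curve of the form
\begin{equation}
\label{eq:curve}
\sum_rh_r\,\vartheta^{\tau,\sigma}_r(z+c)=0.
\end{equation}
These are all the curves algebraically equivalent to $L$. They form a variety $B_{\tau,\sigma}$ of dimension $N+1$, and the map $\C^2\times\Pbb^{N-1}\to B_{\tau,\sigma}$ sending $(c,h)$ to~\eqref{eq:curve} is a local isomorphism. A smooth spectral curve has genus $N+1$.

\begin{defn}
The surface $A$ is \emph{admissible} if $L\cdot D\in2N\Z$ for every divisor $D$.
\end{defn}

On an admissible surface every spectral curve is reduced and irreducible, since its degree is minimal. The group $\NS(A)$ is the kernel of the period map $\det\colon\bigwedge^2\Lambda\to\C$, and $L$ corresponds to $f_1\wedge f_2+Nf_3\wedge f_4$. Computing the six periods, we find that $A$ is admissible in the following two cases.
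\begin{enumerate}
\item The numbers $1,m,\tau,\sigma,\tau\sigma-Nm^2$ are linearly independent over $\Q$. Then $\NS(A)=\Z L$. These parameters are dense.
\item We have $\tau=\sigma$, and $1,m,\tau,\tau^2-Nm^2$ are linearly independent over $\Q$. Then
\begin{equation}
\label{eq:D}
\NS(A)=\Z L\oplus\Z D,\qquad D=f_1\wedge f_4-f_2\wedge f_3,\qquad D^2=-2,\quad L\cdot D=0.
\end{equation}
\end{enumerate}

\subsection{The self-dual system}
\label{sec:BMMM}
Let $C$ be a smooth spectral curve. Choose a symplectic basis $\alpha_0,\dots,\alpha_N,\beta_0,\dots,\beta_N$ of $H_1(C,\Z)$ whose image in $\Lambda$ is given by
$$
\alpha_0\mapsto f_1,\qquad\beta_0\mapsto f_2,\qquad\alpha_i\mapsto f_3,\qquad\beta_i\mapsto f_4\qquad(1\le i\le N).
$$
Such a basis is evident for $m=0$, when a general spectral curve is a tree of $N$ elliptic curves $\xi=\mathrm{const}$ and one curve $\eta=\mathrm{const}$. It is carried from there to any smooth spectral curve by deformation. The holomorphic differentials $d\xi$ and $d\eta$ show that the period matrix $\Pi$ of $C$ satisfies
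\begin{equation}
\label{eq:Pi}
\Pi_{00}=\tau,\qquad\Pi_{0i}=m,\qquad\sum_{j=1}^N\Pi_{ij}=\sigma\qquad(1\le i\le N).
\end{equation}
Contraction with $d\xi\wedge d\eta$ identifies the tangent space to $B_{\tau,\sigma}$ at $C$ with $H^0(C,K_C)$. The periods
$$
a_0=-\oint_{\alpha_0}\eta\,d\xi,\qquad a_i=\oint_{\alpha_i}\xi\,d\eta
$$
are local coordinates on $B_{\tau,\sigma}$, whose coordinate vector fields are the normalized holomorphic differentials. Translating $C$ shifts $a_0$, and shifts all the other $a_i$ by a common constant. Hence $\Pi$ depends only on the differences $a_i-a_j$ with $i,j\ge1$.

Following~\cite{BMMM00, MM00, ABMMZ15}, we regard $a_1,\dots,a_N$ as coordinates of particles, introduce conjugate momenta $p_1,\dots,p_N$, and set
\begin{equation}
\label{eq:theta}
\theta_r(a,p)=\sum_{n\in P_r}\e\Big(\frac12\sum_{i,j=1}^N\Pi_{ij}(a)n_in_j+\sum_{i=1}^Nn_ip_i\Big).
\end{equation}
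The Hamiltonians of the system are the ratios $\theta_r/\theta_0$ for $1\le r\le N-1$.

\subsection{Koroteev--Shakirov operators}
Let $s,w$ be formal variables, and let
$$
[x]=\sum_{k\in\frac12+\Z}(-1)^{k-\frac12}s^{\frac12(k^2-\frac14)}x^k
$$
be the odd Jacobi theta function. Denote by $T_i$ the shift $x_i\mapsto qx_i$. The operators of~\cite{KS20} are
\begin{equation}
\label{eq:O}
O_r=\sum_{n\in\Z^N,\ |n|=r}w^{\sum_in_i(n_i-1)/2}\prod_{i<j}\big[t^{n_i-n_j}x_i/x_j\big]\,T_1^{n_1}\cdots T_N^{n_N},\qquad r\in\Z.
\end{equation}
They are power series in $s,w$ whose coefficients are difference operators of finite order. The constant term of $O_0$ is the Weyl denominator
$$
\delta(x)=\prod_{i<j}\big((x_i/x_j)^{1/2}-(x_j/x_i)^{1/2}\big).
$$
So the Hamiltonians $H_r=O_0^{-1}O_r$ are well defined, as power series whose coefficients are difference operators with rational coefficients. At $w=0$ the operators $H_1,\dots,H_N$ are the elliptic Ruijsenaars operators, and at $s=w=0$ they are the Macdonald operators.

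The operator $T_1\cdots T_N$ commutes with all $O_r$, and $O_{r+N}=w^rO_rT_1\cdots T_N$. Thus~\eqref{eq:conj2} is a statement about $H_1,\dots,H_{N-1}$. If one uses $x^{1/2}[x]$ in place of $[x]$, the $O_r$ change by a common left factor and a rescaling of the $T_i$, which does not affect~\eqref{eq:conj2}.

\subsection{Strategy}
For the first system, we view $(a,p)$ as a line bundle on a spectral curve, and hence as a sheaf on $A$. Its Fourier--Mukai transform is supported on a spectral curve in the dual surface, and the coefficients of that curve are the $\theta_r$. The conjecture~\eqref{eq:conj1} then follows because the transform is symplectic.

For the second system, the Weyl symbols of the $O_r$ are theta functions of $N$ points of $A$, and they define a Lagrangian fibration of the generalized Kummer variety. Suppose that the $H_r$ did not commute. The leading terms of their commutators would give a nonzero holomorphic $2$-form on a general fiber. We show that its cohomology class must be restricted from the total space, which is impossible because the fiber is Lagrangian.

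We develop the general theory in Section~\ref{sec:general}, and treat the two systems in Sections~\ref{sec:FM} and~\ref{sec:KS}.

\section{Quantum Lagrangian fibrations}
\label{sec:general}

In this section we use the analytic topology. By a \emph{hyperk\"ahler manifold} we mean a simply connected projective manifold $X$ for which $H^{2,0}(X)$ is spanned by a symplectic form $\omega$.

\subsection{Quantizations and their relative classes}

\begin{defn}
A \emph{quantization} of a holomorphic symplectic manifold $X$ is a sheaf $\Ac$ of $\C[[\hbar]]$-algebras with an isomorphism $\Ac/\hbar\Ac\simeq\Oc_X$, which is locally isomorphic to $\Oc_X[[\hbar]]$ with a product given by bidifferential operators and satisfying $[f,g]=\hbar\{f,g\}+O(\hbar^2)$. The image of a section in $\Oc_X$ is its \emph{principal symbol}. Isomorphisms of quantizations are required to preserve principal symbols.
\end{defn}

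We recall the local theory, see~\cite{Del95, KaS12}. On a contractible Stein manifold any two quantizations are isomorphic, and every automorphism has the form $\exp\ad g$, where the section $g$ is unique up to $\C[[\hbar]]$. Isomorphisms are given in each order of $\hbar$ by differential operators. Lifts of Darboux coordinates which satisfy the canonical commutation relations determine a unique isomorphism with the Moyal algebra.

Since commutators are divisible by $\hbar$, the Campbell--Hausdorff product $g\circ g'$ converges. Given quantizations $\Ac$ and $\Ac'$, take a cover whose finite intersections are Stein and contractible, and choose local isomorphisms $\phi_\alpha\colon\Ac\to\Ac'$. Write $\phi_\alpha\phi_\beta^{-1}=\exp\ad g_{\alpha\beta}$ with $g_{\beta\alpha}=-g_{\alpha\beta}$. The products $g_{\alpha\beta}\circ g_{\beta\gamma}\circ g_{\gamma\alpha}$ are constants and form a cocycle. Its class is Deligne's \emph{relative class}
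$$
\kappa(\Ac,\Ac')\in H^2(X,\C)[[\hbar]].
$$
It does not depend on the choices, and $\kappa(\Ac,\Ac'')=\kappa(\Ac,\Ac')+\kappa(\Ac',\Ac'')$.

\subsection{Smooth fibrations}
Let $\pi\colon X\to B$ be a proper submersion whose fibers are Lagrangian abelian varieties. Over a small open set $U\subset B$, a Lagrangian section identifies $\pi^{-1}(U)$ with $T^*U/\Gamma$, where $\Gamma$ is a lattice of closed $1$-forms $da_\gamma$. Two such identifications differ by the translation by a closed $1$-form.

The manifold $T^*U$ is quantized by the sheaf of formal $\hbar$-pseudodifferential operators on $U$. Conjugation by $e^{f/\hbar}$ is an automorphism of this sheaf which covers the translation by $df$ and fixes the functions on $U$. It depends only on $df$, and additively. So these sheaves glue to a quantization $\Ac_\pi$ of $X$ containing the commutative subalgebra $\pi^{-1}\Oc_B[[\hbar]]$.

Suppose that $h_1,\dots,h_n$ are functions on $B$ whose differentials form a frame. The vector fields $\partial_i=\{\,\cdot\,,h_i\}$ form a frame along the fibers. We denote the dual frame by $d\varphi_i$, and the differential along the fibers by $d_\pi$.

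\begin{lemma}
\label{lem:A}
Let $\Ac$ be a quantization of an open set $X'\subset X$. Let $H_1,\dots,H_n\in\Ac(X')$ have principal symbols $h_1,\dots,h_n$, and suppose that for some $k\ge1$
$$
[H_i,H_j]=\hbar^{k+1}c_{ij}+O(\hbar^{k+2}).
$$
Then the form $c=\sum_{i<j}c_{ij}\,d\varphi_i\wedge d\varphi_j$ is closed along the fibers, and for every fiber $F$ we have
$$
\kappa(\Ac,\Ac_\pi)\big|_{F\cap X'}=\pm\hbar^{k-1}[c]+O(\hbar^k).
$$
In particular, this class vanishes if the $H_i$ commute.
\end{lemma}

\begin{proof}
Let $\phi\colon\Ac\to\Ac_\pi$ be a local isomorphism with $\phi(H_i)=h_i+\hbar^lb_i$, where $1\le l\le k$. Then
$$
\phi([H_i,H_j])=\hbar^{l+1}(\partial_jb_i-\partial_ib_j)+O(\hbar^{l+2}).
$$
If $l<k$, the form $b=\sum b_i\,d\varphi_i$ is $d_\pi$-closed modulo $\hbar$. So locally $b\equiv d_\pi g$, and composing $\phi$ with $\exp\ad(-\hbar^{l-1}g)$ increases $l$. We may therefore choose local isomorphisms $\phi_\alpha$ with $l=k$. The corresponding forms satisfy $d_\pi b_\alpha\equiv-c$ modulo $\hbar$.

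Applying $\exp\ad g_{\alpha\beta}$ to $\phi_\beta(H_i)$, we find
$$
[g_{\alpha\beta},h_i]=\hbar^k(b_{\alpha,i}-b_{\beta,i})+O(\hbar^{k+1}).
$$
Hence $g_{\alpha\beta}=f_{\alpha\beta}+\hbar^{k-1}g'_{\alpha\beta}$, where $f_{\alpha\beta}$ is a section of $\pi^{-1}\Oc_B[\hbar]$ and $d_\pi g'_{\alpha\beta}\equiv b_\alpha-b_\beta$ modulo $\hbar$. Sections of this form commute modulo $\hbar^k$. So modulo $\hbar^k$ the cocycle defining $\kappa$ is the additive coboundary of $f+\hbar^{k-1}g'$.

On the fiber $F$ the cochain $f$ is locally constant, and contributes nothing to the class. The coboundary of $g'$ represents $\pm[c]$ by the \v Cech--de Rham isomorphism. If the $H_i$ commute, we may take $k$ arbitrarily large.
\end{proof}

\begin{lemma}
\label{lem:B}
Let $B=U$ be a ball, $F$ a fiber, and $\Ac$ a quantization of $X$ with $\kappa(\Ac,\Ac_\pi)|_F=0$. Then $\Ac$ is obtained by regluing $\Ac_\pi$ with automorphisms $\exp\ad f_{\alpha\beta}$, where $f$ is a cocycle with values in $\Oc(U)[[\hbar]]$. Consequently $\Ac(X)\simeq\Oc(U)[[\hbar]]$ is commutative, and every global section of $\Ac/\hbar^l\Ac$ lifts to $\Ac$.
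\end{lemma}

\begin{proof}
Since $X$ retracts onto $F$, we have $\kappa(\Ac,\Ac_\pi)=0$. Adding constants to the $g_{\alpha\beta}$, we arrange that $g_{\alpha\beta}\circ g_{\beta\gamma}\circ g_{\gamma\alpha}=0$.

Suppose that $g=f+\hbar^lg'$ with $f$ as in the statement; this holds for $l=0$ with $f=0$. The principal symbols of the $g'_{\alpha\beta}$ then form a cocycle with values in $\Oc_X$. The map
$$
H^1(X,\C)\otimes\Oc(U)\longrightarrow H^1(X,\Oc_X)=H^0(U,R^1\pi_*\Oc_X)
$$
is surjective, by Hodge theory on the fibers and because $U$ is Stein. Thus $g'_{\alpha\beta}\equiv f'_{\alpha\beta}-u_\alpha+u_\beta$ modulo $\hbar$, where $f'$ is a cocycle with values in $\Oc(U)$. Replace $\phi_\alpha$ by $\exp\ad(\hbar^lu_\alpha)\,\phi_\alpha$, and $g_{\alpha\beta}$ by $(\hbar^lu_\alpha)\circ g_{\alpha\beta}\circ(-\hbar^lu_\beta)$. This replaces $f$ by $f+\hbar^lf'$ and $l$ by $l+1$, and the process converges $\hbar$-adically.

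The resulting gluing maps fix $\Oc(U)[[\hbar]]$, which is therefore a subalgebra of $\Ac(X)$. Since $\Oc(X)=\Oc(U)$, induction on $l$ shows that it maps onto the global sections of each $\Ac/\hbar^l\Ac$.
\end{proof}

\subsection{Hyperk\"ahler manifolds}
We now allow singular fibers. A \emph{Lagrangian fibration} of a hyperk\"ahler manifold is a morphism as in (H1).

\begin{theorem}
\label{thm:automatic}
Let $\pi\colon X\to B$ be a Lagrangian fibration of a hyperk\"ahler manifold of dimension $2n$. Let $B'\subset B$ be a nonempty Zariski open set, $Z\subset X$ a closed subvariety of codimension at least two, and $\Ac$ a quantization of $X'=\pi^{-1}(B')\setminus Z$. If the principal symbols of $H_1,\dots,H_n\in\Ac(X')$ are algebraically independent regular functions on $B'$, then the $H_i$ commute.
\end{theorem}

\begin{proof}
Shrinking $B'$, we may assume that $B'$ is smooth, that $\pi$ is a submersion over it, that the differentials of the principal symbols form a frame, and that $Z$ meets each fiber in codimension at least two.

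Suppose that the $H_i$ do not commute. Their principal symbols Poisson commute, so Lemma~\ref{lem:A} applies with some $k\ge1$ and $c\ne0$. Choose a fiber $F$ on which $c$ is not identically zero. By the Hartogs theorem $c$ extends to a holomorphic $2$-form on $F$, which has a nonzero class $[c]\in H^{2,0}(F)$.

Removing a subvariety of codimension at least two from a complex manifold does not change $H^2$. Hence $\kappa(\Ac,\Ac_\pi)$ is a class on $\pi^{-1}(B')$, and by Lemma~\ref{lem:A} one of its coefficients restricts to $\pm[c]$ on $F$. By (H2), the class $[c]$ is the restriction of a class on $X$. Restriction preserves Hodge types, so $[c]$ is the restriction of a multiple of $[\omega]$. But $\omega|_F=0$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:canonical}
Every hyperk\"ahler manifold $(X,\omega)$ has a quantization $\Ac_X$ with the following properties.
\begin{enumerate}
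\item Every symplectic isomorphism $X\to Y$ lifts uniquely to an isomorphism of $\Ac_X$ with $\Ac_Y$.
\item For every Lagrangian fibration $\pi\colon X\to B$ and every Stein open set $U\subset B$, the algebra $\Ac_X(\pi^{-1}(U))$ is commutative, and its principal symbol map onto $\Oc(U)$ is surjective.
\end{enumerate}
\end{theorem}

\begin{proof}
We first attach a class to a single quantization of any symplectic manifold. It is a substitute for the period of~\cite{Del95, BK04}, chosen to make the proof self-contained.

Let $\iota(\hbar)=-\hbar+\hbar^3$. Let $\Ac^*$ be the opposite ring of $\Ac$, with the new parameter $\hbar_*$ defined by $\hbar=\iota(\hbar_*)$. It is a quantization of the same symplectic form. Passing to opposite rings changes the signs of the $g_{\alpha\beta}$ and of their triple products, so $\kappa(\Ac^*,\Ac'^*)=-\kappa(\Ac,\Ac')\circ\iota$. Therefore
$$
\kappa(\Ac,\Ac^*)-\kappa(\Ac',\Ac'^*)=J\kappa(\Ac,\Ac'),\qquad\text{where}\qquad Jf=f+f\circ\iota.
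$$
The series $J\hbar^k$ begins with $2\hbar^k$ for even $k$, and with $k\hbar^{k+2}$ for odd $k$. So every power series is uniquely of the form $b\hbar+Jf$ with $b$ constant. Define $\cl(\Ac)$ by $\kappa(\Ac,\Ac^*)=b\hbar+J\cl(\Ac)$. This class is natural under restriction and symplectic isomorphisms, and
\begin{equation}
\label{eq:cl}
\cl(\Ac)-\cl(\Ac')=\kappa(\Ac,\Ac').
\end{equation}
For a smooth fibration, coordinates on the base have commuting lifts to $\Ac_\pi^*$. Lemma~\ref{lem:A} thus gives $\cl(\Ac_\pi)|_F=0$.

We claim that a hyperk\"ahler manifold has a quantization $\Ac_X$ with
\begin{equation}
\label{eq:normalization}
\cl(\Ac_X)\in H^{0,2}(X)[[\hbar]],
\end{equation}
and that it is unique up to a unique isomorphism. This claim implies (1).

For existence, start from any quantization $\Ac'$, see (H4), and construct regluing data $g_{\alpha\beta}$ order by order. Suppose that the triple products are constant modulo $\hbar^l$. The subgroup $\C[[\hbar]]+\hbar^l\Ac'$ is central modulo $\hbar^{l+1}$, so their terms of order $l$ form a $2$-cocycle with values in $\Oc_X$. The map $H^2(X,\C)\to H^2(X,\Oc_X)$ is surjective, with kernel $H^{2,0}\oplus H^{1,1}$. Hence, by changing $g$ in order $l$, we can make this cocycle constant and prescribe its component in $H^{2,0}\oplus H^{1,1}$ at will. In view of~\eqref{eq:cl}, we can achieve~\eqref{eq:normalization}.

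For uniqueness, take two quantizations satisfying~\eqref{eq:normalization}, and suppose that the sections $g_{\alpha\beta}$ comparing them are divisible by $\hbar^l$. The coefficient of $\hbar^l$ in their relative class lies in $H^{0,2}$ and maps to zero in $H^2(X,\Oc_X)$, so it vanishes. After subtracting constants, the leading term of $g$ is thus a cocycle. Since $H^1(X,\Oc_X)=0$, it can be removed by changing the $\phi_\alpha$. In the limit we obtain a global isomorphism. It is unique, because the leading term of a nontrivial automorphism would be a nonzero holomorphic vector field on $X$. This proves the claim.

Now let $\pi$ be a Lagrangian fibration, and let $B^\circ\subset B$ be a smooth dense Zariski open set over which it is a submersion. The space $H^{0,2}(X)=\C\bar\omega$ restricts to zero on the fibers over $B^\circ$. So~\eqref{eq:cl} gives $\kappa(\Ac_X,\Ac_\pi)|_F=0$, and Lemma~\ref{lem:B} applies over small balls in $B^\circ$. A commutator in $\Ac_X(\pi^{-1}(U))$ therefore vanishes on a dense open set, and so vanishes.

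Finally, the obstruction to lifting a section of $\Ac_X/\hbar^l\Ac_X$ over $\pi^{-1}(U)$ to the next order lies in
$$
H^1(\pi^{-1}(U),\Oc_X)=H^0(U,R^1\pi_*\Oc_X).
$$
It vanishes on $U\cap B^\circ$ by Lemma~\ref{lem:B}, and hence on $U$ by (H3). This proves (2).
\end{proof}

\section{Self-duality and the modular group}
\label{sec:FM}

In this section $A=A_{\tau,\sigma}$ is admissible, unless stated otherwise. We denote by $\Pc_\la$ the line bundle corresponding to a point $\la$ of the dual surface $\hat A$, and by $\Phi$ the Fourier--Mukai transform. The \emph{degree} of a sheaf is $c_1\cdot L$ on $A$, and $c_1\cdot\hat L$ on $\hat A$. By (S1), all degrees on both surfaces are multiples of $2N$, and $\Phi[1]$ preserves the degree.

\subsection{A vanishing lemma}
The following lemma serves both systems. For ideal sheaves it is known, see~\cite{Gul07}.

\begin{lemma}
\label{lem:vanishing}
Let $E$ be either a torsion free sheaf of rank one on a spectral curve with $\chi(E)=0$, or the sheaf $I_Y\otimes L$ for a subscheme $Y\subset A$ of length $N$. Then $\hat E=\Phi(E)[1]$ is a pure sheaf of dimension one and class $\hat L$, and its support is the set
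$$
\{\la\in\hat A\;|\;H^0(A,E\otimes\Pc_\la)\ne0\}.
$$
\end{lemma}

\begin{proof}
In both cases $E$ lies in the subcategory $\Tc$ of the heart $\Bc(A)$ described in (S2). It has degree $2N$, Euler characteristic zero, and no subsheaf of finite length. A subobject of $E$ in $\Bc(A)$ is a sheaf in $\Tc$, and such a sheaf of degree zero has finite length. Thus $E$ has no nonzero subobject of degree zero. By (S2), the same is true of $\hat E\in\Bc(\hat A)$.

The cohomology sheaves $E'=\mathcal H^{-1}(\hat E)$ and $E''=\mathcal H^0(\hat E)$ have equal ranks, since $\chi(E)=0$. We also have $\deg E'\le0$ and $\deg E''-\deg E'=2N$. If the common rank were positive, then $\deg E''$ would be positive, hence at least $2N$. Then $E'[1]$ would be a nonzero subobject of degree zero, which is impossible.

So the rank is zero. The torsion free sheaf $E'$ vanishes, and $\hat E=E''$ is a torsion sheaf of class $\hat L$ without subsheaves of finite length. The description of the support follows by base change, because $H^2(E\otimes\Pc_\la)=0$ and $\chi(E\otimes\Pc_\la)=0$ for all $\la$.
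\end{proof}

\subsection{The involutivity conjecture}
Let $M=M_{\tau,\sigma}$ be the moduli space of torsion free sheaves of rank one on spectral curves with $\chi=0$. By (S3) it is a projective symplectic manifold of dimension $2N+2$, and the support map $\pi\colon M\to B_{\tau,\sigma}$ is Lagrangian.

The fiber of $\pi$ over a smooth curve $C$ is $\operatorname{Pic}^N(C)$. We identify it with $\C^{N+1}/(\Z^{N+1}+\Pi\Z^{N+1})$, taking Riemann's theta characteristic as the origin, and call the coordinates $p_0,\dots,p_N$. By Riemann's theorem, a line bundle has a nonzero section if and only if $\theta(p\,|\,\Pi)=0$.

\begin{prop}
\label{prop:symplectic}
The map $E\mapsto\hat E$ is an isomorphism of $M$ with the corresponding moduli space for $\hat A$, and it preserves the symplectic form up to a constant factor. The symplectic form of $M$ is a constant multiple of $\sum_{i=0}^Nda_i\wedge dp_i$.
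\end{prop}

\begin{proof}
The map is an isomorphism by Lemma~\ref{lem:vanishing}, applied to $A$ and to $\hat A$, together with (S1). The symplectic form is the Yoneda product on $\operatorname{Ext}^1(E,E)$, with values in the line $\operatorname{Ext}^2(E,E)$. So a map induced by an equivalence or an anti-equivalence multiplies it by a function. This function is constant, because both forms are closed and the dimension exceeds two.

Apply this also to the involution $E\mapsto\mathcal Ext^1(E,\Oc_A)$, which sends a line bundle $E$ on $C$ to $K_C\otimes E^{-1}$. It acts trivially on the base and by $p\mapsto-p$ on the fibers, so it is anti-symplectic. The section $p=0$ is fixed by it, and is therefore Lagrangian. Thus $M$ is locally the quotient of $T^*B_{\tau,\sigma}$ by a lattice, with $p=0$ as the zero section. By (S3), cotangent vectors to the base are identified with tangent vectors to the fibers through Serre duality. Since the $\partial/\partial a_i$ are the normalized differentials, the momenta conjugate to the $a_i$ are the $p_i$, up to a common constant.
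\end{proof}

\begin{theorem}
\label{thm:selfdual}
For all $N$ and all $(\tau,\sigma,m)$, the Hamiltonians $\theta_r/\theta_0$ Poisson commute. If $A$ is admissible, they are independent and the system is self-dual in the following sense. We have $\hat A\simeq A_{\sigma,\tau}$, and the isomorphism $M_{\tau,\sigma}\to M_{\sigma,\tau}$ takes the sheaf $E$ with coordinates $(a,p)$ to a sheaf $\hat E$ on the spectral curve
\begin{equation}
\label{eq:dualcurve}
\sum_r\theta_r(a,p)\,\vartheta_r^{\sigma,\tau}(\la+c)=0,\qquad c=\Big(\frac{p_1+\dots+p_N}{N},\ p_0\Big).
\end{equation}
The support of $E$ is obtained from $\hat E$ by the same rule, up to the map $z\mapsto-z$.
\end{theorem}

In other words, the Hamiltonians of each of the two systems are functions of the particle coordinates of the other.

\begin{proof}
Let $A$ be admissible. The restriction map $\hat A\to\operatorname{Jac}(C)$ is injective, since $H_1(C,\Z)\to\Lambda$ is surjective. Its image corresponds to the orthogonal complement of the kernel of the latter map, which is spanned by $\alpha_0$, $\beta_0$, $\sum_{i\ge1}\alpha_i$ and $\sum_{i\ge1}\beta_i$. By~\eqref{eq:Pi}, this image consists of the points
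$$
j(\la)=(\la_2;\la_1,\dots,\la_1),
$$
where $\la$ is taken modulo $(1,0)$, $(\sigma,Nm)$, $(0,1)$ and $(m,\tau)$. Thus $\hat A\simeq A_{\sigma,\tau}$.

For $(n_0,n)\in\Z\times\Z^N$, the relations~\eqref{eq:Pi} give
$$
\sum_{i,j=0}^N\Pi_{ij}n_in_j=\tau n_0^2+2mn_0|n|+\frac{\sigma|n|^2}{N}+\sum_{i,j=1}^N\Pi_{ij}\bar n_i\bar n_j.
$$
Grouping the terms of the Riemann theta series by the residue of $|n|$ modulo $N$, we obtain
$$
\theta\big(p+j(\la)\,|\,\Pi\big)=\sum_r\theta_r(a,p)\,\vartheta_r^{\sigma,\tau}(\la+c).
$$
By Riemann's theorem and Lemma~\ref{lem:vanishing}, the zero set of this function of $\la$ is the support of $\hat E$. Its divisor is reduced, since the support is irreducible and both have self-intersection $2N$. This proves~\eqref{eq:dualcurve}. The last assertion of the theorem follows from the inversion formula in (S1).

By Proposition~\ref{prop:symplectic}, the map $\hat\pi\colon M\to B_{\sigma,\tau}$ sending $E$ to the support of $\hat E$ is surjective and Lagrangian. By~\eqref{eq:dualcurve}, the ratios $\theta_r/\theta_0$ and the two components of $c$ are pullbacks of local coordinates under $\hat\pi$. So they are independent and Poisson commute for the form $\sum_{i=0}^Nda_i\wedge dp_i$. The ratios do not involve $a_0$ or $p_0$, and we arrive at~\eqref{eq:conj1}.

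Finally, $\Pi$ depends holomorphically on $(a,\tau,\sigma,m)$, and admissible parameters are dense. Hence~\eqref{eq:conj1} holds in general.
\end{proof}

\subsection{Action of $SL(2,\Z)$}
Suppose that $\tau=\sigma$ and that~\eqref{eq:D} holds. Let $\Dc$ be a symmetric line bundle of class $D$. It has $\chi(\Dc)=-1$, so it has index one and defines an isomorphism $\varphi_\Dc\colon A\to\hat A$. Put
$$
\mathsf S(E)=\varphi_\Dc^*\hat E,\qquad\mathsf T(E)=E\otimes\Dc.
$$

\begin{theorem}
\label{thm:modular}
The assignment
$$
\begin{pmatrix}0&1\\-1&0\end{pmatrix}\longmapsto\mathsf S,\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix}\longmapsto\mathsf T
$$
defines a symplectic action of $SL(2,\Z)$ on $M_{\tau,\tau}$. The map $\mathsf T$ preserves each fiber of $\pi$, and $\mathsf S$ exchanges the fibrations $\pi$ and $\hat\pi$.
\end{theorem}

\begin{proof}
The map $\mathsf T$ preserves supports, and it preserves $\chi$ because $L\cdot D=0$. Put $\Phi_0=\varphi_\Dc^*\Phi$. By (S1) we have $\Phi_0(\Dc)=\Dc^{-1}[-1]$, so the isometry $x\mapsto\varphi_\Dc^*\hat x$ of $\NS(A)$ sends $D$ to $-D$. It sends $L$ to an ample class of square $2N$ orthogonal to $D$, that is to $L$. Hence $\mathsf S$ acts on $M_{\tau,\tau}$, and it exchanges $\pi$ and $\hat\pi$ by construction.

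The relations follow from Mukai's computation~\cite{Muk81}. We have $\Phi_0^2=(-1)^*[-2]$. The kernel of the functor $\mathsf T\Phi_0\mathsf T$ is the pullback of $\Dc$ under addition, so this functor sends $E$ to the convolution of $\Dc$ with $(-1)^*E$. Applying $\Phi_0$ gives $\Phi_0\mathsf T\Phi_0\mathsf T=\mathsf T^{-1}\Phi_0(-1)^*[-1]$, whence $(\mathsf T\Phi_0)^3=[-3]$. Since $\mathsf S=\Phi_0[1]$, we conclude that $\mathsf S^2=(-1)^*$ is a central involution and that $(\mathsf T\mathsf S)^3=1$. These are defining relations for $SL(2,\Z)$.

The map $\mathsf T$ is symplectic. The map $\mathsf S$ multiplies the symplectic form by a constant whose square and cube are both equal to $1$, so it is symplectic as well.
\end{proof}

\subsection{The quantum self-dual system}
To remove the center of mass, let $K=K_{\tau,\sigma}$ be a fiber of the Albanese map of $M$. By (S3) it is a hyperk\"ahler manifold of dimension $2N-2$.

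The group $A\times\hat A$ acts on $M$ by translations and twists. Its first factor translates the curve $\pi(E)$ and fixes $\hat\pi(E)$, and its second factor does the opposite. So it permutes transitively, with finite stabilizers, the loci where both curves stay in fixed linear systems, and $K$ is a component of such a locus. The maps $\pi$ and $\hat\pi$ restrict to Lagrangian fibrations $K\to\Pbb^{N-1}$. Indeed, the general fiber of $\pi|_K$ is a translate of the kernel of $\operatorname{Jac}(C)\to A$, which is connected of dimension $N-1$, and likewise for $\hat\pi$.

On $K$ the vector $c$ in~\eqref{eq:dualcurve} is locally constant, so the symplectic form is a multiple of $\sum_id\bar a_i\wedge d\bar p_i$. Affine coordinates on the two bases are the ratios $h_r/h_0$ from~\eqref{eq:curve}, which depend only on $a$, and the Hamiltonians $\theta_r/\theta_0$. We take for $K_{\sigma,\tau}$ the image of $K$ under the duality, and scale its form to make the duality symplectic.

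\begin{cor}
\label{cor:quantum}
Let $A$ be admissible.
\begin{enumerate}
\item The functions $h_r/h_0$ lift to commuting sections of $\Ac_K$ over $\{h_0\ne0\}$, and the Hamiltonians $\theta_r/\theta_0$ lift to commuting sections over $\{\theta_0\ne0\}$.
\item The duality lifts to an isomorphism $\Ac_{K_{\tau,\sigma}}\simeq\Ac_{K_{\sigma,\tau}}$, which exchanges the commutative sheaves $\pi_*\Ac$ and $\hat\pi_*\Ac$.
\item In the setting of Theorem~\ref{thm:modular}, an extension of $SL(2,\Z)$ by a finite subgroup of $A\times\hat A$ acts on $K$ and on $\Ac_K$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (1) and (2) follow from Theorems~\ref{thm:canonical} and~\ref{thm:selfdual}. For (3), note that $SL(2,\Z)$ normalizes $A\times\hat A$ and permutes the Albanese fibers. The group $A\times\hat A$ permutes these fibers transitively with finite stabilizers. So the stabilizer of $K$ in the semidirect product is an extension of the required kind. It acts on $\Ac_K$ by Theorem~\ref{thm:canonical}(1).
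\end{proof}

\begin{remark}
Lemma~\ref{lem:B} gives a concrete description of these sections. Over a small ball in the space of coordinates $\bar a$, the quantum Hamiltonians are commuting formal pseudodifferential operators with principal symbols $\theta_r/\theta_0$. They also commute with the $2N-2$ exponentials $\exp(a_\gamma^\hbar/\hbar)$, where $a_\gamma^\hbar=a_\gamma+O(\hbar)$ are the periods corrected by the cocycle $f$. This is the quantum form of double periodicity in the momenta.
\end{remark}

\section{Commutativity of the Koroteev--Shakirov operators}
\label{sec:KS}

We now realize the operators $H_r$ as sections of a quantization of the generalized Kummer variety, and apply Theorem~\ref{thm:automatic}.

\subsection{Weyl symbols}
Let $z_i=(\xi_i,\eta_i)\in\C^2$ for $1\le i\le N$, and let $\star$ be the Moyal product with $[\xi_i,\eta_j]=\hbar\delta_{ij}$. We substitute
\begin{equation}
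\label{eq:subst}
x_i=\e(\xi_i),\quad T_i=\e(\eta_i),\quad q=e^{4\pi^2\hbar},\quad t=q^{1/2}\e(m),\quad s=\e(\tau),\quad w=\e(\sigma).
\end{equation}
The Weyl symbol of an operator $f(x)T^n$ is then $f(q^{-n/2}x)\,\e(n\cdot\eta)$.

Let $\rho=(\frac{N-1}2,\dots,\frac{1-N}2)$ and $R=S_N\rho+NQ$. For $k\in g\rho+NQ$ put $\epsilon(k)=\operatorname{sgn}(g)$. The Macdonald identity of type $A_{N-1}$, see~\cite{Mac72}, states that $\prod_{i<j}[x_i/x_j]$ equals $\sum_{k\in R}\epsilon(k)s^{k\cdot k/2N}x^k$ up to a nonzero factor depending only on $s$. Inserting this into~\eqref{eq:O}, we see that the Weyl symbol of $O_r$ is a nonzero constant times $\e(r|\eta|/N)\,\Theta_r(z)$, where
\begin{equation}
\label{eq:Theta}
\Theta_r(z)=\sum_{k\in R}\ \sum_{n\in P_r}\epsilon(k)\,\e\Big(\frac{\tau\,k\cdot k}{2N}+m\,k\cdot n+\frac{\sigma\,n\cdot n}2+k\cdot\xi+n\cdot\eta\Big).
\end{equation}
The functions $\Theta_r$ are entire, linearly independent for $0\le r\le N-1$, and free of $\hbar$. They depend only on the differences $z_i-z_j$, so they commute with $\e(r|\eta|/N)$. We regard them as sections of the Moyal sheaf $\Wc$ on the symplectic space
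$$
V=\{z_1+\dots+z_N=0\}=Q\otimes\C^2.
$$

\begin{prop}
\label{prop:Theta}
The functions $\Theta_r$ have the following properties.
\begin{enumerate}
\item They are antisymmetric under $S_N$.
\item For $b\in Q\otimes\Lambda$ we have $\Theta_r(z+b)=e^{\ell_b(z)}\Theta_r(z)$, where $\ell_b$ is an affine function independent of $r$. Its linear part is additive and $S_N$-equivariant in $b$.
\item They span the same space of functions on $V$ as the determinants
$$
\Delta_\la(z)=\det\big(\vartheta_j^{\tau,\sigma}(z_i+\la)\big)_{i,j=1}^N,\qquad\la\in\C^2.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is clear from~\eqref{eq:Theta}. For $\beta\in Q$, the translations by $\beta\otimes f_1$ and $\beta\otimes f_3$ fix each term of the series. The substitutions $k\mapsto k+N\beta$ and $n\mapsto n+\beta$ show that the translations by $\beta\otimes f_2$ and $\beta\otimes f_4$ multiply $\Theta_r$ by
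$$
\e\big(-\tfrac12N\tau\,\beta\cdot\beta-N\beta\cdot\xi\big)\qquad\text{and}\qquad\e\big(-\tfrac12\sigma\,\beta\cdot\beta-\beta\cdot\eta\big)
$$
respectively. This proves (2).

Part (3) is a form of the determinant representation of~\cite{GZ21}. By~\eqref{eq:vartheta}, the determinant $\Delta_\la$ is a signed sum over $k,n\in\Z^N$ such that the $k_i$ are pairwise distinct modulo $N$. For such $k$ we have $|k|=N(N-1)/2+Nl$ with $l\in\Z$, and $k\mapsto(l,\bar k)$ is a bijection onto $\Z\times R$. The sign of the term is $(-1)^{l(N-1)}\epsilon(\bar k)$, up to an overall sign. Splitting $k$ and $n$ into orthogonal components, we get
$$
\Delta_\la(z)=\sum_rG_r(\la)\,\Theta_r(z).
$$
Here $G_r$ is a nonzero Fourier series whose frequencies in $\la_2$ are congruent to $r$ modulo $N$. The $G_r$ are therefore linearly independent, and (3) follows.
\end{proof}

\subsection{The generalized Kummer variety}
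Assume that $A$ is admissible. Let $X$ be the variety of subschemes $Y\subset A$ of length $N$ and sum zero, which is hyperk\"ahler by (H5). The locus of reduced subschemes is the quotient of an open subset of $V$ by a free action of the group
$$
G=S_N\ltimes(Q\otimes\Lambda).
$$
Let $X^\circ\subset X$ consist of the reduced subschemes, together with those whose only non-reduced point has length two and a tangent direction on which $d\xi\ne0$. The complement of $X^\circ$ is a closed subvariety of codimension two.

Let $Y\in X^\circ$ be non-reduced. Since $N\ge3$, its support is represented by a point $z\in V$ with $z_1=z_2$. Put $(u,v)=(z_1-z_2)/\sqrt2$, and complete these functions to linear Darboux coordinates $(u,v,y)$ on $V$. Then
\begin{equation}
\label{eq:chart}
u^2/2,\qquad v/u,\qquad y
\end{equation}
are Darboux coordinates on $X$ near $Y$, and the non-reduced locus is given by $u^2=0$.

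\begin{prop}
\label{prop:fibration}
The map $(\Theta_0:\dots:\Theta_{N-1})$ extends to a surjective morphism $X\to\Pbb^{N-1}$ whose Stein factorization is a Lagrangian fibration. In the chart~\eqref{eq:chart}, the preimage of the $r$-th coordinate hyperplane is given by $\Theta_r/u=0$.
\end{prop}

\begin{proof}
Let $L_\la$ be the translate of $L$ by $\la$. The determinant of the evaluation map $H^0(L_\la)\to H^0(L_\la|_Y)$ is a section of a line bundle on $X$. On the reduced locus it is locally given by $\Delta_\la$. In the chart~\eqref{eq:chart} we may use the basis $1,\xi$ for the functions on the colliding pair of points, and the section is given by $\Delta_\la/u$.

By Proposition~\ref{prop:Theta}, the ratios $\Delta_\la/\Delta_\mu$ are rational functions on $X$. So the nonzero sections above have linearly equivalent divisors, and the linear system which they generate is the one given by the $\Theta_r$. By Lemma~\ref{lem:vanishing}, for every $Y$ there is a $\la$ with $H^0(I_Y\otimes L_\la)=0$. Thus the linear system has no base points.

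The resulting morphism is nonconstant, and its image has dimension at most $N-1<\dim X$. The assertion now follows from (H1).
\end{proof}

\subsection{Regularity of the Hamiltonians}

\begin{prop}
\label{prop:regular}
There is a quantization $\Ac$ of $X^\circ$ in which the elements $\Theta_0^{-1}\star\Theta_r$ are sections over the complement of the preimage of the $0$-th coordinate hyperplane. Here the inverse is taken with respect to $\star$.
\end{prop}

\begin{proof}
For $b\in Q\otimes\Lambda$, let $v_b\in V$ be the constant vector field $\frac12\{\ell_b,\,\cdot\,\}$. It is additive and $S_N$-equivariant in $b$, and it annihilates $\ell_b$. The Moyal product satisfies $e^{\ell_b}\star f=e^{\ell_b}f(z+\hbar v_b)$. Hence Proposition~\ref{prop:Theta} gives
\begin{equation}
\label{eq:qperiod}
\Theta_r(z+b+\hbar v_b)=e^{\ell_b}\star\Theta_r.
\end{equation}
Let $b$ act on $\Wc$ by $f(z)\mapsto f(z+b+\hbar v_b)$. Together with the permutations, this defines an action of $G$ by algebra automorphisms. So $\Wc$ descends to a quantization $\Ac$ of the reduced locus. By~\eqref{eq:qperiod} and antisymmetry, the elements $\Theta_0^{-1}\star\Theta_r$ are $G$-invariant, and they descend too.

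To extend $\Ac$ over the chart~\eqref{eq:chart}, consider the sections
$$
u_1=\tfrac12\,u\star u,\qquad v_1=u^{-1}\star v,\qquad y.
$$
They are invariant under the transposition $(u,v)\mapsto(-u,-v)$. They lift the coordinates~\eqref{eq:chart} and satisfy the canonical commutation relations. Therefore they identify $\Ac$ on $\{u^2\ne0\}$ with the Moyal algebra in these coordinates, and we use the latter to extend $\Ac$ across $u^2=0$. A different representative $z$ changes $(u,v)$ by a sign and $y$ by an affine symplectic map over $\C[[\hbar]]$, so it gives the same extension.

We claim that $u^{-1}\star f$ is a regular section of the extension, for every entire function $f$ on $V$ which is odd in $(u,v)$. Suppose first that $f$ is a polynomial. Then $f=u\star g+v\star g'$, where $g$ and $g'$ are polynomials even in $(u,v)$, and so $u^{-1}\star f=g+v_1\star g'$. The even polynomials are generated over $\C[\hbar]$ by $y$ and by
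$$
u\star u=2u_1,\qquad u\star v=2u_1\star v_1,\qquad v\star v=2u_1\star v_1\star v_1-\hbar v_1,
$$
all of which are regular. This proves the claim for polynomials.

In general, each coefficient of the Weyl symbol of $u^{-1}\star f$ in the new coordinates is obtained from $f$ by a differential operator on $\{u\ne0\}$. Approximating $f$ by its Taylor polynomials, we express this coefficient as a locally uniform limit on $\{u^2\ne0\}$ of functions which are holomorphic across $u^2=0$. By the maximum principle it is holomorphic there as well, and the claim follows.

Finally, we have
$$
\Theta_0^{-1}\star\Theta_r=(u^{-1}\star\Theta_0)^{-1}\star(u^{-1}\star\Theta_r).
$$
The section $u^{-1}\star\Theta_0$ is invertible wherever its principal symbol $\Theta_0/u$ does not vanish. By Proposition~\ref{prop:fibration}, this is the required open set.
\end{proof}

\begin{theorem}
\label{thm:KS}
For every $N$, the Koroteev--Shakirov Hamiltonians $H_r=O_0^{-1}O_r$ pairwise commute, as power series in $s$ and $w$ and identically in $q$ and $t$.
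\end{theorem}

\begin{proof}
Let $A$ be admissible. By Propositions~\ref{prop:fibration} and~\ref{prop:regular}, the sections $\Theta_0^{-1}\star\Theta_r$ with $1\le r\le N-1$ satisfy the hypotheses of Theorem~\ref{thm:automatic}, with $Z=X\setminus X^\circ$. Hence they commute. Each coefficient in $\hbar$ of their commutators is meromorphic in $(z,\tau,\sigma,m)$, so they commute for all values of the parameters.

Now fix $m$. The Weyl symbol of $O_r$ is a convergent power series in $s$ and $w$, and that of $O_0$ has constant term $\delta(x)$. On the set $\delta(x)\ne0$, Taylor expansion in $s$ and $w$ is compatible with Moyal products and inverses, in each order of $\hbar$. Thus every coefficient of the series $[H_r,H_{r'}]$ has zero Weyl symbol.

Such a coefficient is a finite sum $\sum_nf_nT^n$, where the $f_n$ are rational functions of the square roots of $x_i$, $q$ and $t$ whose denominators are products of shifts of $\delta(x)$. We have shown that each $f_n$ vanishes to all orders in $\hbar$ under the substitution~\eqref{eq:subst}, for every $m$. Hence $f_n=0$.
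\end{proof}

\begin{remark}
Lemma~\ref{lem:vanishing} also explains how the two double elliptic systems are related. It takes a point $Y\in X$ to a sheaf with $\chi=-1$ on a spectral curve in $A_{\sigma,\tau}$, and a point of $M_{\tau,\sigma}$ to a sheaf with $\chi=0$ on such a curve. So the two systems have the same spectral curves, and differ in the degree of the line bundle. The Fourier--Mukai transform of a sheaf on a curve has rank $|\chi|$, which is why it gives a self-duality only for $\chi=0$.
\end{remark}

\section{Double elliptic Macdonald polynomials}

As an application, we diagonalize the operators $H_r$. Let $\mathcal R$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_N$ over $\Bbbk=\C(q^{1/2},t^{1/2})$. It has the basis of Macdonald polynomials $\mathrm P_\mu$, indexed by the integer vectors $\mu_1\ge\dots\ge\mu_N$. The first Macdonald operator is diagonal in this basis, with pairwise distinct eigenvalues~\cite{Mac95}.

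\begin{cor}
For each $\mu$ there is a unique series $\Psi_\mu\in\mathcal R[[s,w]]$ with constant term $\mathrm P_\mu$, whose other coefficients have no component along $\mathrm P_\mu$, and which satisfies
$$
O_r\Psi_\mu=\varepsilon_r(\mu)\,O_0\Psi_\mu\qquad\text{for all }r\in\Z,
$$
with some $\varepsilon_r(\mu)\in\Bbbk[[s,w]]$. These series form a topological basis of $\mathcal R[[s,w]]$.
\end{cor}

\begin{proof}
Each coefficient of $O_r$ sends $\mathcal R$ to antisymmetric elements of $x^\rho\,\Bbbk[x^{\pm1}]$, and these lie in $\delta\mathcal R$. So the operators $\delta^{-1}O_r$ act on $\mathcal R[[s,w]]$. Since $\delta^{-1}O_0$ has constant term $1$, the $H_r$ act as well.

The constant term of $H_1$ has simple spectrum. Hence the equation $H_1\Psi=\varepsilon\Psi$ can be solved uniquely, degree by degree in $(s,w)$, with the stated normalization. The solutions $\Psi_\mu$ form a topological basis, because their constant terms form a basis. Their eigenvalues have distinct constant terms, so each $\Psi_\mu$ spans an eigenspace of $H_1$ over $\Bbbk[[s,w]]$. By Theorem~\ref{thm:KS}, every $H_r$ preserves these eigenspaces.
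\end{proof}

\appendix

\section{Hyperk\"ahler manifolds and abelian surfaces}

Here we state the results from the literature that were used above.

\subsection{Hyperk\"ahler manifolds}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$.

\begin{enumerate}
\item[(H1)] Let $\pi\colon X\to B$ be a surjective morphism with connected fibers onto a normal projective variety with $0<\dim B<2n$. Then $\dim B=n$, and the general fiber is a Lagrangian abelian variety~\cite{Mat99}.

\item[(H2)] Let $B'\subset B$ be a smooth Zariski open set over which $\pi$ is a submersion, and $F$ a fiber over $B'$. Then $H^2(X,\C)$ and $H^2(\pi^{-1}(B'),\C)$ have the same image in $H^2(F,\C)$. This is the global invariant cycle theorem~\cite[4.1.1]{Del71}.

\item[(H3)] The sheaf $R^1\pi_*\Oc_X\simeq R^1\pi_*K_X$ is torsion free~\cite{Kol86}.

\item[(H4)] A holomorphic symplectic manifold admits a quantization if the maps $H^i(X,\C)\to H^i(X,\Oc_X)$ are surjective for $i=1,2$. In particular, this holds for projective ones~\cite{NT01, BK04}.

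\item[(H5)] The variety of subschemes of length $N$ and sum zero in an abelian surface is hyperk\"ahler of dimension $2N-2$. Its symplectic form is induced by that of the surface~\cite{Bea83}.
\end{enumerate}

\subsection{Sheaves on abelian surfaces}
Let $(A,L)$ be a polarized abelian surface.

\begin{enumerate}
\item[(S1)] The Poincar\'e bundle defines an equivalence $\Phi\colon D^b(A)\to D^b(\hat A)$, whose composite with the corresponding functor for $\hat A$ is $(-1)^*[-2]$. It exchanges translations with twists by the bundles $\Pc_\la$, and takes convolution to tensor product. On Chern characters it acts by $(r,c_1,\chi)\mapsto(\chi,-\hat c_1,r)$, where $x\mapsto\hat x$ is an isometry $\NS(A)\to\NS(\hat A)$ preserving ampleness. For a nondegenerate line bundle $\Dc$ of index $i$ we have $\varphi_\Dc^*\Phi(\Dc)\simeq H^i(\Dc)\otimes\Dc^{-1}[-i]$. See~\cite{Muk81, Pol03}.

\item[(S2)] Let $\Tc$ be the category of coherent sheaves all of whose nonzero torsion free quotients have positive $L$-degree. Let $\mathcal F$ be the category of torsion free sheaves all of whose subsheaves have nonpositive $L$-degree. The complexes with $\mathcal H^{-1}\in\mathcal F$, $\mathcal H^0\in\Tc$ and no other cohomology form the heart $\Bc(A)$ of a $t$-structure. The functor $\Phi[1]$ takes $\Bc(A)$ onto the heart $\Bc(\hat A)$ defined by $\hat L$. See~\cite{Yos09}, which extends the result of~\cite{Huy08} for K3 surfaces.

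\item[(S3)] Suppose that $L$ is primitive, that $L^2=2N\ge6$, and that all curves in its class are reduced and irreducible. The torsion free sheaves of rank one on these curves with a fixed Euler characteristic form a smooth projective variety $M$ of dimension $2N+2$, and the Yoneda product defines a symplectic form on it~\cite{Muk84}. The support map is Lagrangian. At a line bundle on a smooth curve $C$, the symplectic form pairs the tangent spaces $H^0(C,K_C)$ of the base and $H^1(C,\Oc_C)$ of the fiber by Serre duality, up to a constant~\cite{DM96}. The Albanese variety of $M$ is $A\times\hat A$, and the fibers of the Albanese map are hyperk\"ahler manifolds of dimension $2N-2$, see~\cite[Theorems 0.1 and 0.2]{Yos01}. These theorems are stated for $\chi\ne0$, and the case $\chi=0$ follows by tensoring with $L$.
\end{enumerate}

\end{document}
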